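\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,stmaryrd}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\rank}{rank}
\newcommand{\OO}{\mathcal O}
\newcommand{\Qp}{\mathbb Q_p}
\newcommand{\mm}{\mathfrak m}
\newcommand{\qq}{\mathfrak q}
\newcommand{\br}[1]{\llbracket #1\rrbracket}
\newcommand{\wtimes}{\mathbin{\widehat\otimes}}
\newcommand{\tri}{\mathrm{tri}}

\title{On the distribution of the Breuil--M\'ezard multiplicity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
For $n$-dimensional Galois representations of a $p$-adic field with $p\nmid 2n$, we show that a proper closed subset of the deformation space carries a vanishing proportion of the automorphic Breuil--M\'ezard multiplicity, as soon as one gap between the Hodge--Tate weights tends to infinity. On the way we prove that the patched module is torsion free over the local deformation ring.
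\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Let $n\ge 2$, let $p\nmid 2n$ be a prime and let $F$ be an extension of $\Qp$ of degree $d$. Our coefficient field is a finite extension $L$ of $\Qp$ containing the Galois closure $\widetilde F$ of $F$, with integers $\OO$, uniformizer $\varpi$ and residue field $k$. We enlarge it whenever necessary. Put $G=\GL_n(F)$ and $K=\GL_n(\OO_F)$, and let $Z_0\cong\OO_F^\times$ be the centre of $K$. We fix a continuous $\bar r:G_F\to\GL_n(k)$, with framed deformation ring $R^\square$.

A dominant weight $\lambda=(\lambda_{\kappa,1}\ge\dots\ge\lambda_{\kappa,n})_{\kappa:F\hookrightarrow\widetilde F}$ defines an irreducible algebraic representation $V_\lambda$ of $G$. We measure its size by the \emph{largest} gap,
$$|\lambda|:=\max_{\kappa,i}\,(\lambda_{\kappa,i}-\lambda_{\kappa,i+1}).$$
For an inertial type $\tau$ let $\sigma(\tau)$ be the smooth representation of $K$ attached to it in \cite[\S3]{six}, and put $\sigma(\lambda,\tau):=V_\lambda\otimes\sigma(\tau)$. Let $R(\lambda,\tau)$ be the corresponding potentially crystalline quotient of $R^\square$, constructed by Kisin \cite{kisin}.

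Fix an algebraic character $\zeta$ of $Z_0$. We call $(\lambda,\tau)$ a \emph{$\zeta$-type} if $Z_0$ acts on $V_\lambda$ by $\zeta$ and $\det\tau=1$. The representations of all $\zeta$-types have the same determinant on inertia. Let $R$ be the quotient of $R^\square$ defined by this condition on the determinant. If it is non-zero then it is a domain: since $p\nmid n$, twisting identifies it with a power series ring over a framed deformation ring with fixed determinant, and these are domains by \cite{bip}.

In \cite{pas} Pa\v sk\=unas obtains the Breuil--M\'ezard conjecture \cite{bm} for $\GL_2(\Qp)$ from a single module, with commuting actions of the deformation ring and of $K$. For general $n$ and $F$ the available substitute is the patched module $M_\infty$ of \cite{six}, a module over an $R^\square$-algebra $R_\infty$ with a commuting action of $G$. Let $N$ be its quotient $M_\infty\otimes_{\OO\br{Z_0}}\OO(\zeta)$. We assume that $N\neq0$, as otherwise everything below vanishes. For a $K$-stable lattice $\Theta$ in $\sigma(\lambda,\tau)$ put $M(\Theta):=N\otimes_{\OO\br K}\Theta$. Its support is a union of irreducible components $V(\qq)$ of $\Spec R_\infty\otimes_{R^\square}R(\lambda,\tau)$, called the \emph{automorphic} components. Writing $e$ for Hilbert--Samuel multiplicity and $\ell$ for length, we have
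\begin{equation}\label{mass}
e(\lambda,\tau):=e(M(\Theta)/\varpi)=\sum_{\qq}\ell(M(\Theta)_\qq)\,e(R_\infty/(\qq,\varpi)).
\end{equation}
This number is a linear function of the multiplicities of the Serre weights in $\Theta/\varpi$, and it is the automorphic side of the Breuil--M\'ezard formula, see \cite{eg1}. We ask how it is distributed over the deformation space. For $Y\subset\Spec R$ closed, let $e_Y(\lambda,\tau)$ be the part of the sum \eqref{mass} coming from the components which map into $Y$.

\begin{thm}\label{main}
There are $\delta>0$, depending only on $n$ and $F$, and $\mu>0$ with the following property. For every proper closed subset $Y$ of $\Spec R$ there is a constant $C$ such that, for all $\zeta$-types $(\lambda,\tau)$ with $|\lambda|\ge1$,
$$\left|\frac{e(\lambda,\tau)}{\dim\sigma(\lambda,\tau)}-\mu\right|\le C|\lambda|^{-\delta},\qquad
\frac{e_Y(\lambda,\tau)}{\dim\sigma(\lambda,\tau)}\le C|\lambda|^{-\delta}.$$
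\end{thm}

There is no hypothesis on $\bar r$ or on the ramification of $F$. The estimate is uniform in $\tau$, and it is enough that one gap grows at one embedding.

\begin{cor}\label{dense}
Let $(\lambda_i,\tau_i)$ be $\zeta$-types with $|\lambda_i|\to\infty$, and let $\epsilon>0$. For each $i$ choose any set of automorphic components which contributes at least $\epsilon\, e(\lambda_i,\tau_i)$ to \eqref{mass}. Then the union of the images of the chosen components is Zariski dense in $\Spec R$.
\end{cor}

One of the two ingredients of the proof is the following.

\begin{thm}\label{tf}
The module $N$ is torsion free over $R$.
\end{thm}

These results fall short of the two main problems about $M_\infty$. We do not prove that every component is automorphic, which would give the Breuil--M\'ezard conjecture for $\GL_n$, and we do not prove that $M_\infty$ is independent of global choices. For recent work on these questions see \cite{bll} and \cite{local}. Theorem \ref{main} says nothing about components which are not automorphic.

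Zariski density of crystalline points was proved with the infinite fern of Gouv\^ea--Mazur \cite{gm}, in higher dimension by Chenevier \cite{ch1,ch2} and Nakamura \cite{na1,na2}, and for all $\bar r$ by B\"ockle--Iyengar--Pa\v sk\=unas \cite{bip2}. The closest result to ours is that of Emerton--Pa\v sk\=unas \cite{ep}, who use the fern to show that the support of $M_\infty$ is a union of irreducible components of $\Spec R_\infty$. This leaves open whether a fixed hypersurface can contain, say, half of the components in every weight. Theorem \ref{tf} is a weak form of the flatness studied by Gee--Newton \cite{gn}. For $n=2$, see \cite{bhhms} and \cite{so} for flatness and for the related bounds on Gelfand--Kirillov dimension. Our proof of Theorem \ref{tf} follows the strategy of \cite{ep}. The new point is to apply it to individual sections of the eigenvariety sheaf, which allows us to treat submodules that are not projective over $\OO\br K$.

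The second ingredient is a bound for the kernel of a fixed element of an Iwasawa algebra acting on $V_\lambda$. In the level aspect such bounds are due to Harris \cite{ha}, and they were applied to automorphic forms by Calegari--Emerton \cite{ce}. In the weight aspect they were proved for products of $\SL_2$ by Marshall \cite{ma}, Hu \cite{hu} and Fu \cite{fu}, with a saving in the smallest weight. Like Marshall, we compare the reduction of $V_\lambda$ with induced representations. We use a different lattice, given by the supremum norm near a free orbit of $K/Z_0$ on a Grassmannian. Its reduction is close to being induced from a principal congruence subgroup, so that the bound of Harris applies directly.

In \S\ref{general} we construct these lattices and prove a general statement in the framework of \cite[\S2]{pas}, summed up in \S\ref{summary}. In \S\ref{setup} we recall what we need about $M_\infty$. Theorem \ref{tf} is proved in \S\ref{fern} and Theorem \ref{main} in \S\ref{end}.

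\section{Generalities}\label{general}

For $j\ge1$ put
$$K_j:=1+p^jM_n(\OO_F),\qquad H_j:=Z_0K_j,\qquad P_j:=K_j\cap\SL_n(F),\qquad P:=P_1.$$
Since $p\nmid n$ we have $H_j=Z_0\times P_j$. Since $p$ is odd, $P$ is a uniform pro-$p$ group with lower $p$-series $(P_j)$. Compact modules are turned into right modules by $g\mapsto g^{-1}$.

\subsection{Lattices in algebraic representations}
Let $\mathbf G=\prod_\kappa\GL_n$, so that $K\subset\mathbf G(\OO_{\widetilde F})$. We realize $V_\lambda$ as the space of regular functions $\varphi$ on $\mathbf G$ with $\varphi(bg)=\lambda(b)\varphi(g)$ for lower triangular $b$. The action is by right translation, and $V_\lambda\cdot V_{\lambda'}\subset V_{\lambda+\lambda'}$. If $\omega$ is the fundamental weight indexed by $(\kappa,i)$, then $V_\omega$ is spanned by the $i\times i$ minors $\Delta_1,\dots,\Delta_m$ of the first $i$ rows of the $\kappa$-component.

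\begin{lem}\label{point}
There are a finite extension $E$ of $\widetilde F$ and an integer $c\ge0$ with the following property. For every fundamental weight $\omega$ there are $x\in\mathbf G(\OO_E)$ and an $\OO_E$-linear combination $\Delta$ of the $\Delta_\nu$ such that, with $u:=(\Delta_1/\Delta,\dots,\Delta_m/\Delta)$:
\begin{itemize}
\item[(i)] $\Delta(x\gamma)$ is a unit for all $\gamma\in K$;
\item[(ii)] if $j\ge1$, $\gamma,\gamma'\in K$ and $u(x\gamma)\equiv u(x\gamma')\pmod{p^{j+c}}$, then $\gamma'\gamma^{-1}\in H_j$.
\end{itemize}
\end{lem}

\begin{proof}
There are finitely many $\omega$, so we may treat them one at a time. Choose an $i\times(n-i)$ matrix $A$ over some $\OO_E$ such that the monomials of degree at most $2$ in its entries are linearly independent over $\widetilde F$. For instance, take the entries $t,t^3,t^9,\dots$ with $t$ integral of large degree. Let $x$ be $\bigl(\begin{smallmatrix}1&A\\0&1\end{smallmatrix}\bigr)$ at $\kappa$ and the identity elsewhere.

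The reductions of the vectors $(\Delta_\nu(x\gamma))_\nu$ are non-zero and finite in number. After an unramified extension of $E$ some linear form vanishes on none of them. This gives (i).

Let $W\subset\OO_E^n$ be the span of the rows of $(1\;A)$. We embed $F$ by $\kappa$. A block matrix $X=\bigl(\begin{smallmatrix}X_1&X_2\\X_3&X_4\end{smallmatrix}\bigr)\in M_n(\OO_F)$ preserves $W$ modulo $p^a$ if and only if
$$\Phi(X):=X_2+AX_4-X_1A-AX_3A$$
vanishes modulo $p^a$. If $\Phi(X)=0$, then by the choice of $A$ the same identity holds for a matrix of indeterminates in place of $A$. This forces $X_2=0$, $X_3=0$, and $X$ scalar. So $\Phi$ is an injection of $M_n(\OO_F)/\OO_F$ into a finite free $\mathbb Z_p$-module. Let $p^c$ kill the torsion in its cokernel.

In the situation of (ii) the Pl\"ucker vectors of $W\gamma$ and $W\gamma'$ are proportional modulo $p^{j+c}$. Hence $\gamma'\gamma^{-1}$ preserves $W$ modulo $p^{j+c}$, and so it is scalar modulo $p^j$.
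\end{proof}

\begin{prop}\label{lattice}
There is a constant $C_0$ such that the following holds for all $j\ge1$ and all $\lambda$ with $|\lambda|\ge1$. There are a $K$-stable $\OO_E$-lattice $\Theta$ in $V_\lambda\otimes E$, a smooth representation $U$ of $H_j$ with the same central character as $\Theta/\varpi_E$, and a $K$-equivariant injection $\Theta/\varpi_E\hookrightarrow\Ind_{H_j}^KU$, with
$$\dim\Ind_{H_j}^KU\le\Bigl(1+\frac{C_0\,p^{j[E:\Qp]}}{|\lambda|}\Bigr)^{n^2}\dim V_\lambda.$$
\end{prop}

\begin{proof}
Let $\omega$ correspond to a pair $(\kappa,i)$ at which the gap $|\lambda|$ is attained, and let $x,\Delta,u$ be as in Lemma \ref{point}. Put
$$B:=\{g\in\mathbf G(\OO_E): g\equiv x \bmod p^{j+c}\},\qquad\Omega_0:=BH_j,\qquad\Omega:=BK.$$
Then $\Delta$ is a unit on $\Omega$, and $u(b\gamma)\equiv u(x\gamma)$ modulo $p^{j+c}$ for $b\in B$ and $\gamma\in K$. By Lemma \ref{point} the sets $u(\Omega_0)$ and $u(\Omega_0\gamma)$ are disjoint modulo $p^{j+c}$ if $\gamma\notin H_j$. In particular, $\Omega$ is the disjoint union of the sets $\Omega_0\gamma$ for $\gamma\in H_j\back​slash K$.

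We first construct a function which peaks on $\Omega_0$. Let $\mathcal A\ni0$ be a set of representatives for $\OO_E/p^{j+c}$, and put $h(T):=\prod_{a\in\mathcal A\setminus\{0\}}(1-T/a)$. Let $t\in\OO_E$ have representative $a_0$. As $a$ runs over $\mathcal A\setminus\{a_0\}$, the difference $a-t$ runs over representatives of the non-zero classes. Hence $|h(t)|=1$ if $a_0=0$, and $|h(t)|=|a_0-t|/|t|<1$ otherwise. Put $D:=m\cdot\#\mathcal A$ and
$$s:=\Delta^D\sum_y\prod_{\nu=1}^mh(u_\nu-y_\nu),$$
where $y$ runs over representatives of $u(\Omega_0)$ modulo $p^{j+c}$. This is a homogeneous polynomial of degree $D$ in the $\Delta_\nu$, so it lies in $V_{D\omega}\otimes E$. It satisfies $|s|=1$ on $\Omega_0$ and $|s|<1$ on $\Omega\setminus\Omega_0$.

For any dominant $\xi$ put $\Theta_\xi:=\{\varphi\in V_\xi\otimes E:\varphi(\Omega)\subset\OO_E\}$. This is a $K$-stable lattice, because $\Omega$ is compact, Zariski dense and $K$-stable. Its reduction $\overline\Theta_\xi$ is a space of functions on $\Omega$ with values in the residue field. Take $\Theta=\Theta_\lambda$, and let $U$ be the space of restrictions to $\Omega_0$ of the elements of $\overline\Theta_\lambda$. Frobenius reciprocity gives a map $\overline\Theta_\lambda\to\Ind_{H_j}^KU$, which is injective since the translates of $\Omega_0$ cover $\Omega$.

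The subspace $\bar s\cdot\overline\Theta_\lambda$ of $\overline\Theta_{\lambda+D\omega}$ has dimension $\dim U$ and consists of functions supported on $\Omega_0$. Its translates under $K/H_j$ have disjoint supports. Therefore
$$[K:H_j]\dim U\le\dim V_{\lambda+D\omega}=\dim V_\lambda\cdot\prod_{\alpha>0}\Bigl(1+\frac{D\langle\omega,\alpha^\vee\rangle}{\langle\lambda+\rho,\alpha^\vee\rangle}\Bigr),$$
by Weyl's formula. There are at most $n^2$ roots with $\langle\omega,\alpha^\vee\rangle\ne0$. For each of them this pairing is $1$, and $\langle\lambda+\rho,\alpha^\vee\rangle\ge|\lambda|$. Since $D=m\,p^{(j+c)[E:\Qp]}$, we are done.
\end{proof}

Put $\delta:=1/(2[E:\Qp])$. For the rest of \S\ref{general}, $\sigma$ denotes a representation $V_\lambda\otimes\theta$, where $|\lambda|\ge1$ and $\theta$ is a finite dimensional smooth representation of $K/Z_0$ over a finite extension of $L$. Implied constants do not depend on $\lambda$, on $\theta$, or on this extension.

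\begin{cor}\label{induced}
Suppose that $|\lambda|^\delta\ge p$, and let $j$ be maximal with $p^j\le|\lambda|^\delta$. After extending scalars, $\sigma$ has a $K$-stable lattice whose reduction $\bar\sigma$ embeds in a representation $\Ind_{H_j}^KU$ with the same central character, with cokernel of dimension $O(|\lambda|^{-\delta}\dim\sigma)$.
\end{cor}

\begin{proof}
We have $p^{j[E:\Qp]}/|\lambda|\le|\lambda|^{-1/2}\le|\lambda|^{-\delta}$. Tensor the embedding of Proposition \ref{lattice} with the reduction $\bar\theta$ of a stable lattice in $\theta$, and use $(\Ind U)\otimes\bar\theta\cong\Ind(U\otimes\bar\theta)$.
\end{proof}

\subsection{Elements of the Iwasawa algebra}

\begin{prop}\label{kernel}
If $a\in\OO\br P$ is non-zero, then the kernel of $a$ on $\sigma$ has dimension $O_a(|\lambda|^{-\delta}\dim\sigma)$.
\end{prop}

\begin{proof}
We may assume that $a$ has non-zero image $\bar a$ in $k\br P$, and that $|\lambda|^\delta\ge p$. We first recall the estimate of Harris. Let $g_1,\dots,g_b$ be a basis of $P$. The graded ring of $k\br P$ is $k[X_1,\dots,X_b]$, where $X_i$ is the symbol of $g_i-1$, see \cite[Ch.~7]{ddms}. The element $(g_i-1)^{p^{j-1}}$ vanishes in $k[P/P_j]$. Thus, if $q$ is the symbol of $\bar a$, the cokernel of $\bar a$ on $k[P/P_j]$ has dimension at most
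$$\dim k[X_1,\dots,X_b]/(q,X_1^{p^{j-1}},\dots,X_b^{p^{j-1}})\le\deg(q)\,p^{1-j}\,[P:P_j].$$
Here the inequality comes from counting the monomials which are not divisible by a leading monomial of $q$.

Take $j$, $U$ and $\bar\sigma$ from Corollary \ref{induced}. The group $H_j$ is normal in $K$, and $H_j\cap P=P_j$ is pro-$p$. So the restriction of $\Ind_{H_j}^KU$ to $P$ is a successive extension of copies of the regular representation of $P/P_j$. The kernel of $\bar a$ on it therefore has dimension at most
$$\deg(q)\,p^{1-j}\dim\Ind_{H_j}^KU=O_a(|\lambda|^{-\delta}\dim\sigma).$$
This bounds the dimension of the kernel of $\bar a$ on $\bar\sigma$, and hence that of the kernel of $a$ on $\sigma$.
\end{proof}

\subsection{Summary}\label{summary}
Let $S=\OO\br{y_1,\dots,y_t}$, and let $S\to A$ be a local map of complete local noetherian $\OO$-algebras with residue field $k$. Put $S\br K_\zeta:=S\br K\otimes_{\OO\br{Z_0}}\OO(\zeta)$. In this subsection $N$ is any non-zero compact $A\br K$-module which, over $S\br K$, is a direct summand of a finite sum of copies of $S\br K_\zeta$. In particular, $N$ is free of finite rank over $S\br P$.

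The functor $M(\Theta):=N\otimes_{\OO\br K}\Theta$ is exact on representations with central character $\zeta$, and takes lattices to finite free $S$-modules. For $f\in A$ let $M_f(\Theta)$ be the quotient of $M(\Theta)/fM(\Theta)$ by its $S$-torsion submodule. We write $e$ for the $t$-dimensional Hilbert--Samuel multiplicity of an $A$-module. The multiplicities below are unchanged by extending scalars, if $\varpi$ is replaced by the new uniformizer.

\begin{thm}\label{formal}
Let $\sigma$ have central character $\zeta$, and let $\Theta$ be a $K$-stable lattice in it.
\begin{itemize}
\item[(i)] There is $\mu>0$, depending only on $N$, such that
$$e(M(\Theta)/\varpi)=\mu\dim\sigma+O(|\lambda|^{-\delta}\dim\sigma).$$
\item[(ii)] If $f\in A$ acts injectively on $N$, then $e(M_f(\Theta)/\varpi)=O_f(|\lambda|^{-\delta}\dim\sigma)$.
\end{itemize}
\end{thm}

\begin{proof}
(i) On finite dimensional representations $W$ in characteristic $p$ with central character $\bar\zeta$, the function $\varepsilon(W):=e(M(W))$ is additive. There are only finitely many irreducible $W$, so $\varepsilon(W)=O(\dim W)$, and we may assume that $|\lambda|^\delta\ge p$. View $\bar\zeta$ as a character of $H_1$ which is trivial on $P$, and put
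$$\mu:=\varepsilon(\Ind_{H_1}^K\bar\zeta)/[K:H_1].$$
This is positive, since $M(\Ind_{H_1}^K\bar\zeta)=N\otimes_{\OO\br P}k$ is a non-zero free $S/\varpi$-module. For $U$ as in Corollary \ref{induced}, every irreducible subquotient of $\Ind_{H_j}^{H_1}U$ is $\bar\zeta$. Hence $\varepsilon(\Ind_{H_j}^KU)=\mu\dim\Ind_{H_j}^KU$. As $e(M(\Theta)/\varpi)=\varepsilon(\bar\sigma)$, the assertion follows from that corollary.

(ii) The ring $S\br P$ is a noetherian domain. So the cokernel of the injective endomorphism $f$ of $N$ is a torsion module, and it is a quotient of $\bigoplus_{i=1}^hS\br P/a_iS\br P$ for some non-zero $a_i$. Choose an $\OO$-point of $S$ at which all the $a_i$ specialize to non-zero elements $a_i'\in\OO\br P$. The module $M_f(\Theta)$ is a quotient of $\bigoplus_i(S\otimes\Theta)/a_i(S\otimes\Theta)$, and the rank of a finitely generated module is at most the dimension of any of its fibres. Hence
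$$\rank_SM_f(\Theta)\le\sum_i\dim\sigma/a_i'\sigma=O_f(|\lambda|^{-\delta}\dim\sigma),$$
by Proposition \ref{kernel}. Finally, $e(M_f(\Theta)/\varpi)$ is at most the multiplicity of the same module with respect to $\mm_S$. The latter equals $\rank_SM_f(\Theta)$, because $M_f(\Theta)$ has no $\varpi$-torsion.
\end{proof}

From now on $\Theta_\lambda$ denotes any $K$-stable $\OO$-lattice in $V_\lambda$. The following is a standard density statement, compare \cite{ep}.

\begin{lem}\label{capture}
If $m\in N$ is non-zero, then $m\otimes v\neq0$ in $M(\Theta_\lambda)$ for some $V_\lambda$ with central character $\zeta$ and some $v\in\Theta_\lambda$.
\end{lem}

\begin{proof}
We may assume that $N=S\br K_\zeta$. Then $m$ is an $S$-valued functional on the continuous functions on $K$ with central character $\zeta$. It is enough to show that the regular functions on $\mathbf G$ with this central character are dense among them, since these are spanned by the matrix coefficients of the relevant $V_\lambda$. The regular functions with trivial central character separate the points of $K/Z_0$. By Kaplansky's form of the Stone--Weierstrass theorem they are dense in $C(K/Z_0,L)$. The closure in question is therefore a $C(K/Z_0,L)$-module of functions without a common zero, and so it is the whole space.
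\end{proof}

\section{The setup}\label{setup}

We return to the notation of the introduction. The construction of $M_\infty$ applies to every $\bar r$, because the lift it requires exists by \cite[Thm.~6.4.4]{eg2}. Let $\Pi:=\Hom^{\mathrm{cont}}_\OO(M_\infty,L)$. For a closed point $x$ of $\Spec R_\infty[1/p]$, we write $\mm_x$ for its ideal and $r_x$ for the corresponding representation of $G_F$. Let $T$ be the diagonal torus of $G$, put $T_0:=T\cap K$, and let $J$ be Emerton's Jacquet functor for the upper triangular Borel subgroup.

Let $q_F$ be the cardinality of the residue field of $F$. A crystalline representation of regular weight is \emph{benign} if no ratio of two of its linearized Frobenius eigenvalues lies in $\{1,q_F^{\pm1}\}$, and all its $n!$ refinements are non-critical.

\subsection{The patched module}
We use the following facts from \cite[\S\S2--4]{six}.
\begin{itemize}
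\item[(M1)] We have $R_\infty=R^\square\wtimes_\OO R^p$, where $R^p$ is $\OO$-flat and $R^p[1/p]$ is regular and equidimensional. There is a local map $S\to R_\infty$ from a power series ring over $\OO$, such that $M_\infty$ is finitely generated and projective over $S\br K$.
\item[(M2)] For a lattice $\Theta\subset\sigma(\lambda,\tau)$, the module $M(\Theta)$ is maximal Cohen--Macaulay over $R(\lambda,\tau)\wtimes R^p$. This ring is reduced and equidimensional of dimension $\dim S$.
\item[(M3)] If $r_x$ is benign of weight $\lambda$, then every non-zero $K$-map $V_\lambda\to\Pi[\mm_x]$ extends to an embedding of $V_\lambda\otimes\pi_x$. Here $\pi_x$ is the irreducible unramified principal series attached to $r_x$.
\end{itemize}
By (M1) the module $N$ satisfies the hypotheses of \S\ref{summary}. By (M2) and Lemma \ref{capture}, $R_\infty$ acts on $N$ through
$$A:=R\wtimes_\OO R^p.$$

\subsection{The patched eigenvariety}
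Let $\mathfrak X$, $\mathfrak X^p$ and $\mathcal S$ be the rigid generic fibres of $R^\square$, $R^p$ and $S$. Let $\widehat T$ and $\widehat T_0$ be the character varieties of $T$ and $T_0$. Let $X_\tri\subset\mathfrak X\times\widehat T$ be the trianguline variety, with its second coordinate normalized so as to match $J$. The following is proved in \cite[\S3]{bhs} and \cite[\S3]{bhs2}. These papers take infinite level at all $p$-adic places; see \cite{ep} for the module of \cite{six}.
\begin{itemize}
\item[(X1)] The dual of the Jacquet module of the $R_\infty$-analytic vectors in $\Pi$ is the space of sections of a coherent sheaf $\mathcal J$ on $\mathfrak X\times\mathfrak X^p\times\widehat T$. The fibre of $\mathcal J$ at $(x,\chi)$ is dual to the $\chi$-eigenspace of $J(\Pi[\mm_x]^{\mathrm{an}})$.
\item[(X2)] The sheaf $\mathcal J$ is Cohen--Macaulay. Its schematic support $X$ is reduced, and is a union of irreducible components of $X_\tri\times\mathfrak X^p$.
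\item[(X3)] The space $X$ is equidimensional of the same dimension as $\mathcal S\times\widehat T_0$. It is covered by open affinoids which are finite and surjective over open affinoids of $\mathcal S\times\widehat T_0$.
\end{itemize}
We regard vectors in Jacquet modules as vectors of $\Pi$ by the canonical lifting. Restriction of functionals then attaches to each $m\in M_\infty$ a section $s_m$ of $\mathcal J$. Its value at $(x,\chi)$ is the restriction of $m$ to the eigenspace in (X1).

\subsection{The infinite fern}
We use the following facts from \cite{ch1,ch2,na1,na2} and \cite[\S2]{bhs}.
\begin{itemize}
\item[(G1)] The benign points form a Zariski open and dense subset of the rigid generic fibre of $R(\lambda,1)$.
\item[(G2)] Let $r$ be benign of weight $\lambda$, and let $\chi_w$ be the $n!$ characters occurring in $J(V_\lambda\otimes\pi_r)$, indexed by the refinements $w$ of $r$. Then $(r,\chi_w)$ is a smooth point of $X_\tri$. The image $\mathcal T_w$ of its tangent space in $\mathcal T:=Z^1(G_F,\operatorname{ad}r)$ is the space of first order deformations which are trianguline for $w$.
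\item[(G3)] For benign $r$ we have $\sum_w\mathcal T_w=\mathcal T$.
\end{itemize}

On $X_\tri$, the restriction of the character to $Z_0$ and the restriction of the determinant to inertia determine each other. Hence the subspace $X^\zeta$ of $X$ defined by $\chi|_{Z_0}=\zeta$ is the preimage of $\Spec A$. Let $\widehat T_0^\zeta\subset\widehat T_0$ be defined by the same condition; it is smooth of codimension $d$. Let $\partial:\mathcal T\to\Hom^{\mathrm{cont}}(\OO_F^\times,L)$ be the derivative of the determinant on inertia, so that $\ker\partial$ is the tangent space of $\Spec R[1/p]$ at $r$.

\begin{lem}\label{span}
If $r$ is benign, then $\partial$ is surjective on each $\mathcal T_w$, and we have $\sum_w(\mathcal T_w\cap\ker\partial)=\ker\partial$.
\end{lem}

\begin{proof}
The space $\mathfrak z$ of scalar cocycles corresponds to twists by characters. It lies in every $\mathcal T_w$, and $\partial$ is surjective on it. Let $v\in\ker\partial$. By (G3) we may write $v=\sum v_w$ with $v_w\in\mathcal T_w$. Choose $z_w\in\mathfrak z$ with $\partial z_w=\partial v_w$. Then $v=\sum(v_w-z_w)+\sum z_w$, and $\sum z_w\in\mathfrak z\cap\ker\partial$.
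\end{proof}

\section{Torsion freeness}\label{fern}

Let $N'$ be a non-zero $G$-stable $A$-submodule of $N$. For $V_\lambda$ with central character $\zeta$, let $N'_\lambda$ be the image of $N'\otimes_\OO\Theta_\lambda$ in $M(\Theta_\lambda)$. Let $\mathcal Y\subset\Spec A[1/p]$ be the reduced closure of
$$\bigcup_\lambda\Supp N'_\lambda[1/p].$$
The annihilator of $N'$ vanishes on $\mathcal Y$, and $\mathcal Y$ is non-empty by Lemma \ref{capture}. The elements of $N'$ are functionals on the subspace of $\Pi$ on which $Z_0$ acts by $\zeta$.

We call a closed point $x$ \emph{good} if $r_x$ is benign of such a weight $\lambda$, and there is a $K$-map $V_\lambda\to\Pi[\mm_x]$ whose image is not killed by $N'$. The second condition says that $N'_\lambda$ has non-zero image in the fibre of $M(\Theta_\lambda)$ at $x$. By itself it implies that $x\in\mathcal Y$.

\begin{lem}\label{good}
The good points are Zariski dense in $\mathcal Y$.
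\end{lem}

\begin{proof}
By (M2) the support of the submodule $N'_\lambda$ is a union of irreducible components of the reduced scheme $\Spec R(\lambda,1)\wtimes R^p$. On a dense open subset of this support, $N'_\lambda$ is locally a non-zero direct summand of $M(\Theta_\lambda)$. The benign points of this open subset are good, and they are dense in it by (G1).
\end{proof}

The next lemma is the usual classicality statement.

\begin{lem}\label{classical}
Let $\mathcal U\subset X^\zeta$ be an affinoid, and let $(x',\chi')\in\mathcal U$. Suppose that $\chi'|_{T_0}$ is a dominant algebraic weight $\lambda'$, all of whose gaps are sufficiently large in terms of $\mathcal U$. Then every $\chi'$-eigenvector in $J(\Pi[\mm_{x'}]^{\mathrm{an}})$ lies in the $G$-subrepresentation generated by the image of a $K$-map $V_{\lambda'}\to\Pi[\mm_{x'}]$.
\end{lem}

\begin{proof}
For each fixed $t\in T$, the valuation of $\chi'(t)$ is bounded on $\mathcal U$. So for large gaps $\chi'$ has non-critical slope, and the eigenvector is locally $V_{\lambda'}$-algebraic by \cite[Thm.~4.4.5]{em}. Write $\chi'=\lambda'\eta$ with $\eta$ unramified. By second adjointness for smooth representations, the eigenvector lies in the image of a $G$-map $V_{\lambda'}\otimes\pi\to\Pi[\mm_{x'}]$. Here $\pi$ is the unramified principal series induced from a twist of $\eta$ by a modulus character.

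For $i\ne i'$, the valuation of $\eta_i(p)/\eta_{i'}(p)$ differs by a bounded amount from $\sum_\kappa(\lambda'_{\kappa,i'}-\lambda'_{\kappa,i})$, and so it is large in absolute value. Hence $\pi$ is irreducible, and is generated by $\pi^K$.
\end{proof}

\begin{prop}\label{leaf}
Let $x$ be good, and let $w$ be a refinement of $r_x$. Then the tangent space of $\mathcal Y$ at $x$ contains $(\mathcal T_w\cap\ker\partial)\oplus T_x\mathfrak X^p$.
\end{prop}

\begin{proof}
By (M3), $\Pi[\mm_x]$ contains a copy of $V_\lambda\otimes\pi_x$ which is not killed by $N'$. Let $v$ be a non-zero $\chi_w$-eigenvector in its Jacquet module. Since $V_\lambda\otimes\pi_x$ is irreducible and $N'$ is $G$-stable, some element of $N'$ is non-zero on $v$. Let $m\in M_\infty$ be a lift of this element. Then $z:=(x,\chi_w)$ lies in $X^\zeta$, and $s_m(z)\neq0$.

By (X2), (G2) and (M1), the space $X$ is smooth at $z$ and coincides with $X_\tri\times\mathfrak X^p$ near $z$. Being Cohen--Macaulay, $\mathcal J$ is locally free near $z$. Hence $s_m$ has no zero in a Zariski open neighbourhood of $z$. By Lemma \ref{span} the space $X^\zeta$ is smooth at $z$, of the same dimension as $\mathcal S\times\widehat T_0^\zeta$. Its tangent space at $z$ maps onto $(\mathcal T_w\cap\ker\partial)\oplus T_x\mathfrak X^p$.

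By (X3), after shrinking the base, we find an affinoid neighbourhood $\mathcal U$ of $z$ in $X^\zeta$ such that:
\begin{itemize}
\item $\mathcal U$ is finite and surjective over an open affinoid $\mathcal W\subset\mathcal S\times\widehat T_0^\zeta$;
\item $z$ is the only point of $\mathcal U$ above its image $a\in\mathcal W$;
\item $s_m$ has no zero on $\mathcal U$.
\end{itemize}
Let $\mathcal Z\subset\mathcal U$ be the preimage of $\mathcal Y$, a closed analytic subset. Let $\Sigma\subset\mathcal W$ be the set of points whose weight is algebraic and has large gaps in the sense of Lemma \ref{classical}.

We claim that every $(x',\chi')\in\mathcal U$ above $\Sigma$ lies in $\mathcal Z$. Indeed, $m$ is non-zero on some $\chi'$-eigenvector, because $s_m$ does not vanish at this point. By Lemma \ref{classical}, some $G$-translate of $m$ is non-zero on the image of a $K$-map $V_{\lambda'}\to\Pi[\mm_{x'}]$. Thus $x'\in\Supp N'_{\lambda'}$, which proves the claim.

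The set $\Sigma$ is Zariski dense in a neighbourhood of $a$. To see this, fix a large integer $b$ and use the weights $\lambda+(q_F-1)p^b\xi$, where $\xi$ runs over the strictly dominant weights with trivial central character, with no condition on the coordinate in $\mathcal S$. The image of $\mathcal Z$ in $\mathcal W$ is a closed analytic subset containing $\Sigma$, so it contains a neighbourhood of $a$. Since $\mathcal U\to\mathcal W$ is finite and $z$ is the only point above $a$, we obtain
$$\dim_z\mathcal Z=\dim_a\mathcal W=\dim_z\mathcal U.$$
As $\mathcal U$ is smooth at $z$, it follows that $\mathcal Z$ contains a neighbourhood of $z$. So the tangent space of $\mathcal U$ at $z$ maps into that of $\mathcal Y$ at $x$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tf}]
Let $f\in R$ and suppose that its kernel $N'$ on $N$ is non-zero. We apply the above to $N'$. The regular locus of $\mathcal Y$ is open and dense, so by Lemma \ref{good} it contains a good point $x$. By Proposition \ref{leaf} and Lemma \ref{span}, the tangent space of $\mathcal Y$ at $x$ is the whole tangent space of $\Spec A[1/p]$. Therefore
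$$\dim_x\mathcal Y=\dim T_x\mathcal Y\ge\dim_x\Spec A[1/p],$$
and $\mathcal Y$ contains an irreducible component of $\Spec A[1/p]$. Since $f$ vanishes on $\mathcal Y$, it lies in a minimal prime of $A$. The ring $A$ is flat over the domain $R$ by (M1), so $f=0$.
\end{proof}

\section{Proof of the main theorem}\label{end}

\begin{proof}[Proof of Theorem \ref{main}]
The first estimate is Theorem \ref{formal}(i). For the second, choose a non-zero $f\in R$ which vanishes on $Y$. It acts injectively on $N$ by Theorem \ref{tf}. Let $V(\qq)$ be an automorphic component which maps into $Y$, so that $f\in\qq$. By (M2), $M(\Theta)_\qq$ is a vector space over the residue field of $\qq$, and $\qq\cap S=0$. Hence $M_f(\Theta)_\qq=M(\Theta)_\qq$. The associativity formula for multiplicities now gives
$$e_Y(\lambda,\tau)\le e(M_f(\Theta)/\varpi),$$
and the assertion follows from Theorem \ref{formal}(ii).
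\end{proof}

\begin{proof}[Proof of Corollary \ref{dense}]
Let $Y$ be the closure of the union. Then we have $e_Y(\lambda_i,\tau_i)\ge\epsilon\,e(\lambda_i,\tau_i)$ for all $i$. If $Y$ were a proper subset, dividing by $\dim\sigma(\lambda_i,\tau_i)$ and applying Theorem \ref{main} would give $0\ge\epsilon\mu$.
\end{proof}

\end{document}
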